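# Theta bases and finite generation for all upper cluster algebras of full rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the theta functions which are Laurent polynomials form a basis of every upper cluster algebra of full rank. No acyclicity, green sequence, or affineness is assumed. We then show that, in characteristic zero, such an algebra is Noetherian if and only if the full Fock–Goncharov conjecture holds for it. In that case it is finitely generated and Gorenstein, with rational singularities. The main tool is a formula expressing the coefficients of theta functions as numbers of solutions of Bethe-type equations.

## 1. Introduction

Cluster algebras can be badly singular. Muller, Rajchgot and Zykoski [MRZ] list three possible substitutes: the lower bound algebra, the upper cluster algebra, and the span of the convergent theta functions. They prove that the first is always normal and Cohen–Macaulay. This paper treats the other two, which, unlike the first, do not depend on a seed.

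Let $\tilde B=(b_{ik})$ be an $m\times n$ integer matrix **of rank $n$** whose top $n\times n$ block is skew-symmetrizable. This covers every exchange matrix with principal coefficients. Let $\mathcal U_\Bbbk\subset\Bbbk[x_1^{\pm1},\dots,x_m^{\pm1}]$ be its upper cluster algebra over $\Bbbk$, with the frozen variables inverted.

Gross, Hacking, Keel and Kontsevich [GHKK] attach to each $g\in\mathbb Z^m$ a formal Laurent series $\theta_g$ with nonnegative integer coefficients. Let $\Theta$ be the set of $g$ for which $\theta_g$ is a Laurent polynomial.

**Theorem A.** *Let $\Bbbk$ be $\mathbb Z$ or any field. Then $\{\theta_g:g\in\Theta\}$ is a basis of $\mathcal U_\Bbbk$. Moreover, if $\theta_g$ occurs in the expansion of $F\in\mathcal U_\Bbbk$, then the Newton polytope of $\theta_g$ is contained in that of $F$.*

In the notation of [GHKK], this gives $\operatorname{mid}(\mathcal A_{\rm prin})=\operatorname{up}(\mathcal A_{\rm prin})$ for every seed. Taking torus invariants gives $\operatorname{mid}(\mathcal X)=\operatorname{up}(\mathcal X)$. By the statement on Newton polytopes, a subset of the same basis is a basis when some frozen variables are not inverted.

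Berenstein, Fomin and Zelevinsky asked when an upper cluster algebra is finitely generated [BFZ, Problem 1.27]. In full rank the answer is as follows.

**Theorem B.** *The following are equivalent.*

- (a) *$\mathcal U_\Bbbk$ is Noetherian for some field $\Bbbk$ of characteristic zero.*
- (b) *$\mathcal U_{\mathbb Z}$ is a finitely generated ring.*
- (c) *Some element of $\mathcal U_{\mathbb Z}$ has a Laurent monomial in which all of $x_1,\dots,x_n$ have negative exponents.*
- (d) *$\Theta=\mathbb Z^m$. Equivalently, by Theorem A, the full Fock–Goncharov conjecture holds.*

*When these hold, $\mathcal U_\Bbbk$ is normal and Gorenstein, hence Cohen–Macaulay, for every field $\Bbbk$. It has rational singularities in characteristic zero and is $F$-rational in positive characteristic.*

Full rank cannot be dropped from Theorem B. There is a finitely generated coefficient-free upper cluster algebra which is not log terminal [BMRS].

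### Previous results

*Bases.* It is proved in [GHKK] that the $\theta_g$ with $g\in\Theta$ span a subalgebra of $\mathcal U$. Equality is proved there when the cluster complex lies in no half-space, for example when there is a maximal green sequence. Qin [Qi] treats injective-reachable seeds and Zhou [Zh] the once-punctured torus; see [MQ] for other surfaces. In all these cases $\Theta=\mathbb Z^m$.

*Finite generation and singularities.* Locally acyclic cluster algebras are finitely generated [Mu] and have canonical singularities [BMRS]. Finite generation and the Gorenstein property are obtained in [GHKK] from hypotheses on global monomials. An argument of Keel, presented in [CMMM], deduces canonical singularities from the existence of enough global functions. Infinitely generated examples are due to Speyer [Sp] and, with principal coefficients, to Gross, Hacking and Keel [GHK]. I know of no earlier necessary and sufficient condition.

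### Method

Theorem A rests on two further results.

- Theorem 3.2 is *theta reciprocity*. Cheung, Magee, Mandel and Muller [CMMM] proved it when both sides are finite, and expected it in general. We need the general case, since finiteness is what we must prove.
- Theorem 4.1 shows that the coefficients of theta functions count actual rational curves, given by explicit equations. The idea of deducing convexity from non-archimedean disks is due to Keel and Yu [KY], who work on smooth affine varieties. We replace affineness by an estimate that comes from skew-symmetry.

## 2. Conventions and quoted results

Let $e_1,\dots,e_m$ be the standard basis of $N=\mathbb Z^m$. Choose positive integers $\delta_k$ with $b_{jk}\delta_k=-b_{kj}\delta_j$ for $j,k\le n$, and put $f_k=e_k/\delta_k$. There is a skew form $\omega$ on $\mathbb Q^m$ with $\omega(e_i,f_k)=b_{ik}$.

By full rank, the radical of $\omega$ meets the span of $e_1,\dots,e_n$ trivially. So we can make $\omega$ nondegenerate by adding frozen variables whose rows in $\tilde B$ are zero. This replaces $\mathcal U$ by a Laurent polynomial ring over $\mathcal U$ and affects neither theorem. We assume from now on that $\omega$ is nondegenerate.

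Index monomials by the dual lattice $M=\{p:\omega(N,p)\subset\mathbb Z\}$, setting $x^p=\prod_i x_i^{\omega(e_i,p)}$. For a series $F$ and $v\in\mathbb R^m$, put
$$\operatorname{val}_vF=\inf\{\omega(v,p):p\in\operatorname{Supp}F\}.$$

Call $F\in\Bbbk[M]$ **regular** if, for all $k\le n$ and $d>0$, the sum of the terms of $F$ with $\omega(e_k,p)=-d$ is divisible by $(1+x^{f_k})^d$. This says that $F$ is Laurent in the initial cluster and in its $n$ neighbours [BFZ, §4]. In particular, elements of $\mathcal U_\Bbbk$ are regular.

The constructions below use only the following **datum**: two $\omega$-dual lattices $N,M$, linearly independent vectors $e_k\in N$, and vectors $f_k\in M$ with $e_k=\delta_kf_k$ and $\delta_k\in\mathbb Q_{>0}$. Exchanging $(N,e_k)$ with $(M,f_k)$ gives the **dual datum**. Its theta functions are written $\bar\theta$.

A point of $\mathbb R^m$ is **generic** if its coordinates are linearly independent over $\mathbb Q$. Put
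$$C^\pm=\{Q\in\mathbb R^m:\pm\,\omega(e_k,Q)>0\text{ for all }k\le n\}.$$

We use the following facts from [GHKK, Theorems 0.3, 1.12, 1.13, 3.5 and Proposition 6.4]. They apply to any datum, by specializing the principal coefficient case for the matrix $(\omega(e_j,f_k))$.

**(S1) Walls.** There is a consistent scattering diagram in $\mathbb R^m$ whose incoming walls are the hyperplanes $e_k^\perp$, acting by $x^p\mapsto x^p(1+x^{f_k})^{\pm\omega(e_k,p)}$. Each wall may be taken to be a rational polyhedral cone in some $\beta^\perp$, with $0\ne\beta\in\sum\mathbb Nf_k$, acting by
$$x^p\mapsto x^p(1+x^\beta)^{\pm c\,\omega(\beta,p)},\qquad c>0,\quad c\,\omega(\beta,M)\subset\mathbb Z.$$
The **order** of $\beta$ is the sum of its coefficients. There are finitely many walls of each order.

**(S2) Broken lines.** A broken line for $g\in M\setminus0$ comes from infinity and ends at a generic point $Q$. It carries an exponent $p$, initially $g$, and has velocity $-p$. On crossing a wall it may replace $p$ by $p+j\beta$, with weight $\binom{c|\omega(\beta,p)|}{j}$.

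The series $\theta_{g,Q}$ is the weighted sum of the final monomials, and $\theta_0=1$. The series for different $Q$ are related by wall-crossing. We write $\theta_g^\pm$ when $Q\in C^\pm$, and $\theta_g=\theta_g^+$.

The coefficient of $x^g$ is $1$, and every exponent $p$ lies in $g+\sum\mathbb Nf_k$. The order of $p$ means the order of $p-g$. Since there is no cancellation, scaling broken lines gives
$$r\cdot\operatorname{Supp}\theta_g\subset\operatorname{Supp}\theta_{rg}\qquad(r\ge1).\tag{1}$$

**(S3) Products.** We have $\theta_a\theta_b=\sum_q\alpha(a,b;q)\theta_q$ as formal series. Here $\alpha(a,b;q)\ge0$ is the weighted number of pairs of broken lines for $a$ and $b$ that end at a generic point sufficiently near $q$ and have final exponents summing to $q$. In particular, $\theta_g^r-\theta_{rg}$ has nonnegative coefficients at every $Q$.

**(S4) Polynomial theta functions.** The set $\Theta$ is a saturated submonoid of $M$. For $g\in\Theta$, the polynomial $\theta_g$ is regular. For the datum of $\tilde B$ it lies in $\mathcal U_{\mathbb Z}$, and the initial cluster monomials, with frozen variables inverted, are theta functions.

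## 3. Reciprocity

Call an exponent $p$ of $\theta_{g,Q}$ **$v$-minimal** if every exponent $p'$ of smaller order has $\omega(v,p')>\omega(v,p)$. The infimum defining $\operatorname{val}_v$ may be taken over the $v$-minimal exponents.

**Lemma 3.1.** *Fix $v\in\mathbb R^m$ and $\ell\ge0$. There is an open cone $O$ containing $v$ such that, for generic $Q\in O$, the series $\theta^+_g$ and $\theta_{g,Q}$ have the same $v$-minimal exponents of order at most $\ell$.*

*Proof.* Let $O$ be defined by $\omega(\beta,\cdot)>0$ for all $\beta$ of order at most $\ell$ with $\omega(\beta,v)>0$. It is convex and contains $C^+$ and $v$. A wall of order at most $\ell$ that meets $O$ has $\omega(v,\beta)\ge0$. Crossing it changes the coefficient of $x^p$ only through exponents $p'$ of smaller order with $\omega(v,p')\le\omega(v,p)$. So crossing it in either direction preserves $v$-minimal exponents. ∎

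Replacing $\omega$ by $-\omega$ leaves broken lines unchanged and exchanges $C^+$ with $C^-$. So the lemma also holds for $\theta^-$ and the functional $\omega(\cdot,v)$.

**Theorem 3.2.** *For all $g,v\in M$, including when the value is $-\infty$,*
$$\inf_{p\in\operatorname{Supp}\theta_g^+}\omega(v,p)=\inf_{u\in\operatorname{Supp}\theta_v^-}\omega(u,g).$$

*Proof.* We may assume $g,v\ne0$. By the symmetry just noted, it suffices to take a $v$-minimal exponent $p$ of $\theta_g^+$ and find $u\in\operatorname{Supp}\theta^-_v$ with $\omega(u,g)\le\omega(v,p)$. We do this by reversing a broken line.

Choose $\eta\in\mathbb R^m$ whose coordinates, together with $1$, are linearly independent over $\mathbb Q$. By Lemma 3.1, for each small rational $\varepsilon>0$ some broken line for $g$ ends at $v+\varepsilon\eta$ with exponent $p$. There are finitely many combinatorial types of such lines, so one type occurs for arbitrarily small $\varepsilon$.

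Say this type bends on the walls $\mathfrak d_i\subset\beta_i^\perp$, with constants $c_i$, for $1\le i\le L$. Its exponents are $p_0=g$ and $p_i=p_{i-1}+j_i\beta_i$, where $p_L=p$ and $0<j_i\le c_i|\omega(\beta_i,p_i)|$. Define
$$T_i(q)=q+j_i\frac{\omega(\beta_i,q)}{\omega(\beta_i,p_i)}\beta_i,\qquad S_i=(T_L\cdots T_{i+1})^{-1}.$$
The map $T_i$ preserves $\omega$, fixes $\beta_i^\perp$ pointwise, and sends $p_{i-1}$ to $p_i$. Hence $S_ip=p_i$.

Traced backwards from its endpoint, the broken line consists of the segments $s\mapsto S_i(v+\varepsilon\eta+sp)$. It bends at parameters $s_i=a_i+\varepsilon b_i$, where
$$a_i=-\frac{\omega(\beta_i,S_iv)}{\omega(\beta_i,p_i)}\in\mathbb Q$$
and $b_i$ is independent of $\varepsilon$. These parameters satisfy
$$s_1\ge\dots\ge s_L>0,\qquad S_i(v+\varepsilon\eta+s_ip)\in\mathfrak d_i.\tag{2}$$
The conditions (2) are linear in $\varepsilon$, so they hold for all small real $\varepsilon>0$. In particular $a_1\ge\dots\ge a_L\ge0$. Let $L'$ be the number of positive $a_i$. Descending induction shows that $T_iv=v$ for $i>L'$, so $S_{L'}v=v$.

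For small rational $\varepsilon'>0$ and $1\le i\le L'$, put $s_i'=(1-\varepsilon'b_i)/a_i$. Then $0<s_1'\le\dots\le s'_{L'}$, with equalities exactly where the original bends were simultaneous. With $\varepsilon_i=\varepsilon'/s_i'$ we have
$$p+\varepsilon'\eta+s_i'v=s_i'\bigl(v+\varepsilon_i\eta+(a_i+\varepsilon_ib_i)p\bigr).$$
By (2), $S_i$ maps this point into $\mathfrak d_i$. Set $s'_0=0$ and $s'_{L'+1}=\infty$. The segments
$$s\mapsto S_i(p+\varepsilon'\eta+sv),\qquad s_i'\le s\le s'_{i+1},$$
therefore form a continuous path. It starts at the generic point $Q'=g+\varepsilon'S_0\eta$, and genericity keeps it away from all rational cones of codimension two.

The directions $u_i=S_iv$ of this path satisfy
$$u_{L'}=v,\qquad u_{i-1}=u_i+a_ij_i\beta_i,\qquad 0<a_ij_i\le c_i|\omega(\beta_i,u_i)|.$$
Choose $r\ge1$ such that all $ra_i$ are integers. Traversed from infinity, the path is then a broken line for $rv$ with final exponent $ru_0$. Moreover
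$$\omega(u_0,g)=\omega(S_0v,S_0p)=\omega(v,p).$$

The exponent $ru_0$ does not depend on $\varepsilon'$, and $Q'\to g$ as $\varepsilon'\to0$. By Lemma 3.1 for $\theta^-$, some exponent $u'$ of $\theta^-_{rv}$ has $\omega(u',g)\le r\,\omega(v,p)$. By (S3), $u'$ is a sum of $r$ exponents of $\theta_v^-$. One of them is the required $u$. ∎

## 4. Theta functions count solutions of Bethe equations

Let $K$ be a complete, algebraically closed, non-archimedean field of characteristic zero, with surjective valuation $\operatorname{val}:K^\times\to\mathbb R$. The residue characteristic is arbitrary. Fix a homomorphism $a\mapsto t^a$ from $\mathbb R$ to $K^\times$ with $\operatorname{val}t^a=a$.

Fix a generic $Q$, a vector $v\in N$, and $d\in\mathbb N^n$. Given monic $P_k\in K[z]$ of degrees $d_k$, put
$$x^p(z)=t^{\omega(Q,p)}\,z^{\omega(v,p)}\prod_kP_k(z)^{\omega(e_k,p)}\quad(p\in M),\qquad y_k(z)=x^{f_k}(z).$$
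Note that $y_k$ does not involve $P_k$. Call $(P_k)$ a **Bethe tuple** if the $P_k$ are pairwise coprime, all their roots are nonzero of positive valuation, and
$$1+y_k(z)\equiv0\pmod{P_k(z)}\qquad(1\le k\le n).\tag{3}$$

**Theorem 4.1.** *There are finitely many Bethe tuples. Their number, counted with the scheme-theoretic multiplicities given by (3), is the coefficient of $x^{v+\sum d_ke_k}$ in $\bar\theta_{v,Q}$.*

For example, let $n=1$ and $y_1=t^qz^{-c}$ with $q,c>0$. Then (3) says that $P_1$ divides $z^c+t^q$, and there are $\binom c{d_1}$ solutions.

### 4.1. The tropical formula

A **particle set** is a finite set $A$ whose elements have colours $k(a)\in\{1,\dots,n\}$ and weights $w_a\in\mathbb Z_{>0}$. Put $\beta_a=w_ae_{k(a)}$ and $\beta_I=\sum_{a\in I}\beta_a$.

Consider a rooted metric tree whose leaves are infinite edges labelled by $A\sqcup\{0\}$. The path from the root to the leaf $0$ is the **spine**, and the other edges are **branches**. The **label** of an edge is the set $I$ of particles beyond it. Map the tree to $\mathbb R^m$ by $\varphi$, where $\varphi(\text{root})=Q$. Moving away from the root, $\varphi$ has velocity $\beta_I$ on a branch and $v+\beta_I$ on the spine.

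For small generic $h\in\mathbb R^A$, set
$$T_A=\sum\ \prod_\nu|\omega(u_\nu,\beta_{I(\nu)})|.$$
The sum is over trivalent trees with univalent root such that each leaf $a$ maps into the hyperplane $\omega(\cdot,\beta_a)=h_a$. The product is over the trivalent vertices $\nu$. Here $u_\nu$ is the velocity entering $\nu$, and $I(\nu)$ is the label of one branch leaving $\nu$.

The tropical description of theta functions ([Ma, §3, Theorem 3.9], building on [GPS, CPS]) says that the coefficient in Theorem 4.1 equals
$$\sum_{A:\ \beta_A=\sum d_ke_k}\frac{T_A}{|\operatorname{Aut}A|}\prod_{a\in A}\frac{(-1)^{w_a-1}}{w_a^2\,\delta_{k(a)}},\tag{4}$$
where $A$ runs over isomorphism classes.

We recall the derivation, to fix the normalization. Let $D_\beta x^u=\omega(u,\beta)x^{u+\beta}$. The $k$-th incoming wall of the dual datum has logarithm $\sum_w\gamma_{k,w}D_{we_k}$, where $\gamma_{k,w}=(-1)^{w-1}/(w^2\delta_k)$. The coefficient is a polynomial in the $\gamma_{k,w}$. Its polarization is computed from incoming walls $\exp(\epsilon_aD_{\beta_a})$ with $\epsilon_a^2=0$. By consistency, these walls may be translated to $\omega(\cdot,\beta_a)=h_a$. Two walls with disjoint labels $I,J$ then produce one new wall, in direction $-\beta_I-\beta_J$, with factor $|\omega(\beta_I,\beta_J)|$. The broken lines of the resulting diagram are the trees counted by $T_A$.

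### 4.2. An a priori bound

For a particle set $A$, let
$$D_A=\{(z_a)\in\mathbb G_m^A: z_a\ne z_b\text{ whenever }k(a)\ne k(b)\}.$$
Put $P_k=\prod_{k(a)=k}(z-z_a)^{w_a}$, and define $\Phi:D_A\to\mathbb G_m^A$ by $\Phi_a=-y_{k(a)}(z_a)$. Set $h_a=w_a\delta_{k(a)}\operatorname{val}\Phi_a$. Explicitly,
$$h_a=\omega\Bigl(Q+\operatorname{val}(z_a)\,v+\sum_{k(b)\ne k(a)}\operatorname{val}(z_a-z_b)\,\beta_b,\ \beta_a\Bigr).\tag{5}$$

Suppose all $\operatorname{val}z_a\ge0$. The disks $\{\operatorname{val}(z-c)\ge\tau\}$, for $\tau\ge0$ and $c\in\{0\}\cup\{z_a\}$, form a rooted tree with time coordinate $\tau$. It need not be trivalent, and particles of one colour may share a leaf. Define $\varphi$ as above.

Along a branch with label $I$, including its endpoints,
$$\omega(\varphi,\beta_I)=\sum_{a\in I}h_a.\tag{6}$$
To see this, sum (5) over $a\in I$. The terms with $b\in I$ cancel by skew-symmetry, and the remaining terms give $\omega(\varphi,\beta_I)$.

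**Lemma 4.2.** *There is a constant $R$, depending only on the datum, $Q$, $v$ and $A$, with the following property. If all $\operatorname{val}z_a\ge0$ and $h=0$, then*
$$R^{-1}\le\operatorname{val}z_a\le R,\qquad\operatorname{val}(z_a-z_b)\le R\ \text{ whenever }k(a)\ne k(b).$$

*Proof.* For $q\in\mathbb R^m$ let $q^\circ=\{\beta\in\mathbb Q^m:\omega(q,\beta)=0\}$. Then $Q^\circ=0$. For rational $u$, the space $u^\circ$ has codimension at most one, and $(q+su)^\circ\cap u^\circ$ does not depend on $s$.

By (6), the velocity of every branch leaving a vertex lies in $\varphi^\circ$ at that vertex. So no branch leaves the root, which means that all $\operatorname{val}z_a>0$. Fix one of the finitely many combinatorial types of tree.

*The spine.* We claim that $\varphi^\circ\cap u^\circ=0$ on each spine edge of velocity $u$. This holds on the first edge. If it holds on an edge, then at the next vertex $\varphi^\circ$ is a line $\mathbb Q\beta$ with $\omega(u,\beta)\ne0$, and all branches leaving that vertex are parallel to $\beta$. The next spine velocity $u'$ has $\omega(u',\beta)=\omega(u,\beta)\neq0$, so the claim persists. The equation $\omega(\varphi,\beta)=0$ determines the time of the vertex. Thus the type determines the times and positions of all spine vertices, and hence all $\operatorname{val}z_a$.

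*The branches.* We claim that $\varphi^\circ\cap\beta^\circ=\mathbb Q\beta$ on each branch of velocity $\beta$. This holds for branches leaving the spine. It persists through any vertex whose outgoing velocities are all parallel to $\beta$.

Call the remaining branch vertices *turning*. At a turning vertex some outgoing velocity $\beta'\in\varphi^\circ$ is not parallel to $\beta$, so $\omega(\beta,\beta')\ne0$. Then $\varphi^\circ$ is the plane spanned by $\beta$ and $\beta'$, and $\omega$ is nondegenerate on it. So the claim holds on every outgoing edge.

The position of a turning vertex lies on the line in direction $\beta$ through the preceding turning or spine vertex. It also lies on the transverse hyperplane $\omega(\cdot,\beta')=0$. So the type determines this position. A linear function equal to $1$ on every $e_k$ increases along branches with speed at least $1$. Hence the times of turning vertices are bounded.

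Finally, the paths to two particles of different colours separate either at a spine vertex, or at a vertex with a turning vertex at or beyond it. This bounds $\operatorname{val}(z_a-z_b)$. ∎

**Lemma 4.3.** *The equation $\Phi=1$ has finitely many solutions with all $\operatorname{val}z_a>0$. Their number, with multiplicities, is*
$$N_A=T_A\Big/\prod_a w_a\delta_{k(a)}.$$

*Proof.* We first show that the number is unchanged by a small perturbation of the equation.

The functions $z_a$, together with the $z_a-z_b$ for $k(a)\ne k(b)$, embed $D_A$ as a closed subvariety of a torus. On the locus where all $\operatorname{val}z_a\ge0$, their valuations fill a finite union of closed polyhedra. By (5), $h$ is an affine function of these valuations.

Affine images of closed polyhedra are closed. So, for a small closed box $W$ around $0$, each face of these polyhedra that meets $h^{-1}(W)$ also meets $h^{-1}(0)$. The two intersections have the same recession cone. By Lemma 4.2, $h^{-1}(W)$ is therefore bounded and avoids every locus $\operatorname{val}z_a=0$.

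Let $H\subset(\mathbb G_m^A)^{\rm an}$ be the polyannulus corresponding to $W$, and put
$$Z=\Phi^{-1}(H)\cap\{\text{all }\operatorname{val}z_a\ge0\}.$$
We have shown that $Z$ is affinoid and is open in $\Phi^{-1}(H)$. Thus $Z\to H$ is a morphism of affinoids without boundary, so it is finite [Be, Corollary 2.5.13]. It is flat, because $\Phi$ maps between smooth varieties of equal dimension. Since $H$ is connected, its degree is constant.

We may therefore count solutions of $\Phi=\eta$, where $\eta\in H$ gives a generic $h$. The $z_a$ are then distinct. For a fixed type of tree, $h$ is an affine function of the edge lengths. So only trivalent types with univalent root can occur. These have $|A|$ bounded edges, and their affine function must be invertible. The trees that can occur are thus those counted by $T_A$.

Fix such a tree. The indicator vectors of the sets $I(\nu)$ form a basis of $\mathbb Z^A$, by induction on the tree. By (6), the sums $\sum_{a\in I(\nu)}h_a$ depend triangularly on the edge lengths, with diagonal entries $\omega(u_\nu,\beta_{I(\nu)})$. Hence the linear part of $\operatorname{val}\Phi$, as a function of the vertex times $\tau_\nu$, has determinant of absolute value
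$$\mu=\prod_\nu|\omega(u_\nu,\beta_{I(\nu)})|\Big/\prod_aw_a\delta_{k(a)}.$$

For each $\nu$, choose two points of $\{0\}\cup\{z_a\}$ that separate at $\nu$, and let $\zeta_\nu$ be their difference. The $\zeta_\nu$ are linear coordinates. The configurations with the given tree form the affinoid torus $\operatorname{val}\zeta_\nu=\tau_\nu$.

On this torus, each $z_a$ and each $z_a-z_b$ equals some $\pm\zeta_\nu$ times a unit congruent to $1$. So the reduction of $\Phi/\eta$ is a translate of an isogeny of degree $\mu$. It follows that $\Phi/\eta$ is finite and flat of degree $\mu$ over the unit torus. Summing over trees proves the lemma. ∎

### 4.3. Proof of Theorem 4.1

Let $A_0$ have $d_k$ particles of colour $k$, all of weight one. The group $S=\prod_kS_{d_k}$ acts on $D_{A_0}$, and $\Phi$ is equivariant. Let $V$ be the coordinate ring of the finite scheme in Lemma 4.3.

For $\pi\in S$, let $A(\pi)$ be the set of cycles of $\pi$, weighted by their lengths. The fixed locus of $\pi$ is $D_{A(\pi)}$, and $\Phi$ restricts to the map defined for $A(\pi)$. We claim that
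$$\operatorname{tr}(\pi\mid V)=N_{A(\pi)}.\tag{7}$$

Only fixed points contribute to the trace. The local statement at a fixed point is algebraic, so we may check it over $\mathbb C$. The variables and the equations carry the same representation $E\oplus E'$ of $\pi$, where $E$ is the fixed subspace and $E'$ its invariant complement.

Deform the equations $\Phi-1$ to $\Phi-1-c+\varepsilon\operatorname{pr}_{E'}$. Here $c\in E$ is a small regular value of the restricted map, and $\varepsilon$ is small and general. This is a flat equivariant deformation of a finite complete intersection, so the trace does not change. At a fixed solution the Jacobian preserves $E$ and $E'$ and is invertible on both. Thus each fixed solution is simple and contributes $1$ to the trace. The number of fixed solutions is the multiplicity of the restricted system. This proves (7).

The proportion of $\pi\in S$ with $A(\pi)\cong A$ is $1/(|\operatorname{Aut}A|\prod w_a)$, and such $\pi$ have sign $\prod(-1)^{w_a-1}$. By (7) and Lemma 4.3, the dimension of the sign-isotypic part $V^{\rm sgn}$ is exactly (4).

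It remains to identify $V^{\rm sgn}$. Let $\mathcal O=K[D_{A_0}]$, let $J=(\Phi_a-1)_a$, and let $\Delta$ be the product of the Vandermonde determinants of the colours. Then $\mathcal O^{\rm sgn}=\Delta\mathcal O^S$.

Let $\rho_k(z)=\sum_j\rho_{kj}z^j$ be the remainder of $1+y_k$ modulo $P_k$, so that $\rho_{kj}\in\mathcal O^S$. The ideal $J$ is generated by the $\rho_{k(a)}(z_a)$. Hence $J^{\rm sgn}\subset\Delta\cdot(\rho_{kj})$, and Cramer's rule gives the reverse inclusion. Therefore
$$(\mathcal O/J)^{\rm sgn}\cong\mathcal O^S/(\rho_{kj})$$
as $\mathcal O^S$-modules. The right side is the coordinate ring of the scheme (3). Restricting to the points whose roots have positive valuation proves the theorem. ∎

## 5. Proof of Theorem A

Fix a generic $Q\in C^-$. The **leading exponent** of a nonzero Laurent polynomial is the one minimizing $\omega(Q,\cdot)$. Since $\omega(Q,e_k)$ and $\omega(Q,f_k)$ are positive, both $\theta_g$ and $\bar\theta_g$ have leading exponent $g$.

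**Proposition 5.1.** *Let $F$ be a regular Laurent polynomial over a field, with leading exponent $g$. Then $\omega(u,g)\ge\operatorname{val}_vF$ for all $v\in N$ and all $u\in\operatorname{Supp}\bar\theta_v^-$.*

*Proof.* The regular polynomials supported in $\operatorname{Supp}F$ form a vector space defined over the prime field. So we may assume that $F$ has coefficients in the prime field.

Write $u=v+\sum d_ke_k$. We need a Bethe tuple of degree $d$ over a valued extension of the prime field, with valuation trivial on the prime field. In characteristic zero, apply Theorem 4.1 to a field $K$ of residue characteristic zero.

In characteristic $\ell>0$, apply Theorem 4.1 to fields $K_j$ in which $\operatorname{val}\ell=j$, for $j=1,2,\dots$. Fix a nonprincipal ultrafilter. Take the ring of sequences in $\prod K_j$ with valuations bounded below, modulo the sequences whose valuations tend to $\infty$ along the ultrafilter. This is a valued field of characteristic $\ell$. The bounds of Lemma 4.2 do not depend on $j$, so the Bethe tuples over the $K_j$ define a Bethe tuple over this field.

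Now substitute $x^p(z)$ for $x^p$ in $F$, and call the resulting rational function $F(z)$. At a root of $P_k$ of multiplicity $\mu$, the function $x^p(z)$ has order $\mu\,\omega(e_k,p)$, while $1+y_k$ has order at least $\mu$. Since $F$ is regular, $F(z)$ has no pole there. Hence $F(z)$ is a Laurent polynomial in $z$.

Each $x^p(z)$ has order $\omega(v,p)$ at $z=0$. So every power of $z$ in $F(z)$ has exponent at least $\operatorname{val}_vF$.

On the other hand, $P_k$ reduces to $z^{d_k}$ for the Gauss valuation. So $t^{-\omega(Q,g)}F(z)$ reduces to a nonzero multiple of $z^{\omega(u,g)}$. This power of $z$ therefore occurs in $F(z)$, which proves the inequality. ∎

**Corollary 5.2.** *If $F$ is regular with leading exponent $g$, then $\operatorname{Supp}\theta_g\subset\operatorname{Newt}F$.*

*Proof.* Choose $r\ge1$ with $rg\in N$. Proposition 5.1, together with Theorem 3.2 for the dual datum, gives
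$$\operatorname{val}_v\bar\theta_{rg}\ge r\operatorname{val}_vF\qquad\text{for all }v\in N.$$
So $\bar\theta_{rg}$ is a Laurent polynomial supported in $r\operatorname{Newt}F$.

By (S4), $\bar\theta_{rg}$ is regular for the dual datum. Its leading exponent $rg$ lies in $M$. Applying the same argument to it, with the two data exchanged, gives
$$\operatorname{Supp}\theta_{rg}\subset\operatorname{Newt}\bar\theta_{rg}\subset r\operatorname{Newt}F.$$
Now use (1). ∎

*Proof of Theorem A.* Let $F\ne0$ be regular over $\Bbbk$, with leading term $cx^g$. By Corollary 5.2, applied over $\mathbb Q$ if $\Bbbk=\mathbb Z$, we have $g\in\Theta$. Moreover $F-c\theta_g$ is regular and supported in $\operatorname{Newt}F$, and all its exponents have larger $\omega(Q,\cdot)$ than $g$.

Since $\operatorname{Newt}F$ has finitely many lattice points, repeating this step terminates. It expresses $F$ as a combination of theta functions supported in $\operatorname{Newt}F$.

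Thus $\mathcal U_\Bbbk$ is contained in the set of regular polynomials, which is contained in the span of the $\theta_g$ with $g\in\Theta$. By (S4), that span is contained in $\mathcal U_\Bbbk$, so all three coincide. The $\theta_g$ are linearly independent because their leading exponents differ. ∎

In particular, $\mathcal U_\Bbbk=\mathcal U_{\mathbb Z}\otimes\Bbbk$, and $\mathcal U_\Bbbk$ is the intersection of the Laurent rings of the initial cluster and its $n$ neighbours.

## 6. Proof of Theorem B

Consider the closed convex cone
$$\mathcal C=\{v\in\mathbb R^m:\operatorname{val}_vF\ge0\text{ for all }F\in\mathcal U_{\mathbb Z}\}.$$
It lies in the cone spanned by $e_1,\dots,e_n$, because $\mathcal U$ contains the $x_i$ and the inverses of the frozen variables. So (c) implies $\mathcal C=0$. The implications (d)⇒(c) and (b)⇒(a) are clear. It remains to prove
$$\mathcal C=0\Rightarrow\text{(d)}\Rightarrow\text{(b)},\qquad\text{(a)}\Rightarrow\mathcal C=0,$$
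together with the statements on singularities.

We use the following form of the minimax theorem.

**(MM)** A nonzero, closed, pointed convex cone contains some $u\ne0$ such that $\omega(w,u)\ge0$ for all $w$ in the cone. If the cone is rational polyhedral, $u$ can be chosen rational.

Indeed, the zero-sum game with payoff $\omega$ on a compact slice of the cone has value zero, by skew-symmetry.

### 6.1. If $\mathcal C=0$, then $\Theta=M$

Suppose $\Theta\ne M$. Since $\Theta$ is a saturated monoid, the cone $\{w:\omega(w,\Theta)\ge0\}$ is nonzero. It is pointed by (S4). Choose $u$ in it by (MM). By duality, $u$ lies in the closure of the cone spanned by $\Theta$. We show that $u\in\mathcal C$.

Choose $g_0$ deep in the interior of the cone spanned by $\Theta$. For $s\ge0$, let $g_s$ be a point of $M$ nearest to $g_0+su$. Then $g_s\in\Theta$ by saturation. Since $\omega(u,u)=0$, there is a constant $c$ with $\omega(u,g_s)\le c$ for all $s$.

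Suppose $u\notin\mathcal C$. Taking powers shows that $\operatorname{val}_u$ is unbounded below on $\mathcal U$. By Theorem A, some $\theta_g$ with $g\in\Theta$ has a $u$-minimal exponent $p$ with $\omega(u,p)<-c$.

For large $s$, the point $g_s+p$ lies in the cone $O$ that Lemma 3.1 attaches to $u$. So there is a broken line for $g$ ending near $g_s+p$ with exponent $p$. Pairing it with the straight line for $g_s$ gives $\alpha(g,g_s;g_s+p)>0$.

The product $\theta_g\theta_{g_s}$ is a Laurent polynomial, so positivity gives $g_s+p\in\Theta$. But $\omega(u,g_s+p)<0$, contradicting the choice of $u$. ∎

### 6.2. If $\Theta=M$, then (b) and the statements on singularities hold

For $v\in M$, the left side of Theorem 3.2 is now finite for every $g$. So $\theta_v^-$ has finite support, and $g\mapsto\operatorname{val}_v\theta_g$ is the minimum of finitely many rational linear functions.

Fix a rational polytope $\Pi$ with $0$ in its interior. It follows that
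$$\Gamma=\{(g,d)\in M\times\mathbb N:\operatorname{Newt}\theta_g\subset d\,\Pi\}$$
is the set of lattice points of a rational polyhedral cone. So $\Gamma$ is a finitely generated normal monoid.

By Theorem A, the graded ring
$$\mathcal R=\bigoplus_{d\ge0}\{F\in\mathcal U_\Bbbk:\operatorname{Newt}F\subset d\,\Pi\}\,T^d$$
has the basis $\theta_gT^d$, for $(g,d)\in\Gamma$. Its graded pieces have finite rank. Subtracting leading terms shows that the basis elements indexed by generators of $\Gamma$ generate $\mathcal R$. Since $\mathcal U_\Bbbk=\mathcal R/(T-1)$, this proves (b).

Over a field, the initial algebra of $\mathcal R$ is the normal monoid algebra $\Bbbk[\Gamma]$. A graded algebra with a finitely generated normal initial algebra is normal and Cohen–Macaulay. It has rational singularities in characteristic zero and is $F$-rational otherwise [CHV, Corollary 2.3]. These properties pass to $\mathcal U_\Bbbk$, because $\mathcal R[T^{-1}]=\mathcal U_\Bbbk[T^{\pm1}]$. Finally, the canonical module of $\mathcal U_\Bbbk$ is free [BMRS], so $\mathcal U_\Bbbk$ is Gorenstein. ∎

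### 6.3. If (a) holds, then $\mathcal C=0$

Write $\mathcal U=\mathcal U_\Bbbk$. For $v\in\mathcal C$, let $\mathfrak p_v=\{F\in\mathcal U:\operatorname{val}_vF>0\}$.

**Step 1. The ring $\mathcal O=\mathcal U_{\mathfrak p_v}$ is a localization of a finitely generated normal subalgebra $R\subset\mathcal U$.**

The residue field $\kappa$ of $\mathcal O$ lies in the residue field of $\operatorname{val}_v$, so it is finitely generated over $\Bbbk$. For a monomial valuation, the rational rank and the residual transcendence degree add up to $m$. Abhyankar's inequality therefore gives $\dim\mathcal O\ge m-\operatorname{trdeg}_\Bbbk\kappa$.

Choose a finitely generated normal $R\subset\mathcal U$ containing the $x_i$, generators of $\mathfrak p_v$, and elements whose residues generate the field $\kappa$. Let $\mathcal O'=R_{\mathfrak p_v\cap R}$. It has dimension $m-\operatorname{trdeg}\kappa$, and its completion is a domain.

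The map $\widehat{\mathcal O'}\to\widehat{\mathcal O}$ is surjective, so by dimension it is an isomorphism. Hence $\mathcal O\subset\widehat{\mathcal O'}\cap\operatorname{Frac}\mathcal O'=\mathcal O'$.

**Step 2. The cone $\mathcal C$ is rational polyhedral.**

Apply Step 1 to a point $v$ in the relative interior of $\mathcal C$. The cone of all $w$ with $\operatorname{val}_w\ge0$ on $R$ is rational polyhedral. Its smallest face containing $v$ contains $\mathcal C$.

Conversely, let $w$ lie in that face. Each $F\in R\setminus\mathfrak p_v$ has an exponent $p$ with $\omega(v,p)=0$. Then $\omega(w,p)=0$, so $\operatorname{val}_wF=0$. Thus $\operatorname{val}_w\ge0$ on $\mathcal O\supset\mathcal U$, and $w\in\mathcal C$.

**Step 3. A divisor over $\operatorname{Spec}\mathcal U$.**

Suppose $\mathcal C\ne0$. By (MM), choose a primitive $v\in N\cap\mathcal C$ with
$$\omega(w,v)\ge0\qquad\text{for all }w\in\mathcal C.\tag{8}$$
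Apply Step 1 to this $v$. Its conclusion survives extension of scalars, so we now assume that $\Bbbk$ is algebraically closed. Let $\xi\in\operatorname{Spec}R$ be the centre of $\operatorname{val}_v$, with residue field $\kappa$. Put
$$\Omega=\bigwedge_i d\log x_i,\qquad\sigma=\sum_{i<j}\omega(e_i,e_j)\,d\log x_i\wedge d\log x_j.$$

On each of the $n$ neighbouring cluster tori, $\Omega$ is a nowhere vanishing volume form and $\sigma$ is regular. For $\sigma$, note that its terms involving $x_k$ sum to $\delta_k\,d\log x^{f_k}\wedge d\log x_k$, and that $d\log x^{f_k}\wedge d\log(1+x^{f_k})=0$.

Since $\mathcal U$ is the intersection of these $n+1$ Laurent rings, every height-one prime of $\mathcal U$ comes from a divisor on one of the tori. So $\xi$ has an affine neighbourhood $X$ on whose smooth locus $\Omega$ is a nowhere vanishing volume form and $\sigma$ is regular.

The invariant volume form of a torus has at most a simple pole along any divisorial valuation. It has a pole exactly along the monomial ones. Thus $X$ is log canonical with $K_X\sim0$, and the divisor $E$ of $\operatorname{val}_v$ is a log canonical place of $X$.

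Let $\mathfrak a_j\subset\mathcal O_X$ be the ideal of functions vanishing to order at least $j$ along $E$. We claim that $\bigoplus_j\mathfrak a_j$ is finitely generated. Take a $\mathbb Q$-factorial dlt modification $(W,\Delta+E)$ of $X$ on which $E$ appears. Birkar's theorem [Bi, Theorem 1.1] applies to a log canonical pair $(W,\Delta+E)$, projective and birational over $X$, with $E$ $\mathbb Q$-Cartier and $K_W+\Delta+E\sim_{\mathbb Q,X}0$. It says that $(W,\Delta)$ has a good minimal model over $X$. Since $K_W+\Delta\sim-E$, the claim follows.

Choose $d$ with $\mathfrak a_{jd}=\mathfrak a_d^j$ for all $j$, and let $Y$ be the blow-up of $\mathfrak a_d$. It is normal. The preimage of $V(\mathfrak a_d)$ is irreducible, because the graded ring of a valuation is a domain, and it is the divisor $E$. Hence $\operatorname{div}_Y\Omega=-E$, and $(Y,E)$ is log canonical.

The field $\Bbbk(E)$ is the function field of the torus with character lattice $M\cap v^\perp$. Up to sign, the residue of $\Omega$ along $E$ is the invariant volume form of this torus.

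Choose $r\ge1$ with $rv\in M$. Since $\omega(v,v)=0$, the monomial $x^{rv}$ restricts to a nonconstant function $\chi\in\Bbbk(E)$. The form $\sigma$ has a logarithmic pole along $E$, with
$$\operatorname{Res}_E\sigma=\pm\tfrac1r\,d\log\chi.\tag{9}$$

**Step 4. The function $\chi$ is algebraic over $\kappa$.**

Otherwise $\chi$ has a pole along some prime divisor $G$ of the normalization of $E$, with $G$ dominating the closure of $\xi$.

Suppose $\operatorname{Res}_E\Omega$ has no pole along $G$. Then the different of $(Y,E)$ has coefficient zero at $G$. By adjunction for log canonical surface pairs [Ko, §§3.3, 4.1], both $Y$ and $E$ are smooth at the generic point of the image of $G$. There $\sigma$ is a section of $\Omega^2_Y(\log E)$, so its residue is regular along $G$. This contradicts (9).

So $\operatorname{Res}_E\Omega$ has a pole along $G$. Hence $\operatorname{ord}_G$ is the monomial valuation given by some $w\in N$. Since $\chi$ has a pole along $G$, we have $\omega(w,v)<0$.

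Every $F\in R\setminus\mathfrak p_v$ restricts on $E$ to a nonzero element of $\kappa$, which has order zero along $G$. Thus $\operatorname{val}_{v+\varepsilon w}F=0$ for small $\varepsilon>0$. By concavity, $\operatorname{val}_{v+\varepsilon w}F\le0$ for all $\varepsilon>0$.

Choose $\varepsilon>0$ so small that $\operatorname{val}_{v+\varepsilon w}\ge0$ on a finite set of generators of $R$. This valuation then vanishes on $R\setminus\mathfrak p_v$, so it is nonnegative on $\mathcal O\supset\mathcal U$. Therefore $v+\varepsilon w\in\mathcal C$, contradicting (8).

**Step 5. A contradiction from the trace.**

Replace $(X,\xi)$ by an étale neighbourhood with residue field $\kappa(\chi)$. Replace $E$ by the component of its pullback determined by the inclusion $\kappa(\chi)\subset\Bbbk(E)$. This component is again a log canonical place, and we construct $\mathfrak a_d$ and $Y$ for it as in Step 3. We may thus assume that $\chi\in\kappa$.

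Let $c=\dim\mathcal O_{X,\xi}$. Choose $t_1,\dots,t_{m-c}\in\mathcal O_{X,\xi}$ lifting a transcendence basis of $\kappa$, with $t_1$ lifting $\chi$. Choose a minimal reduction $(s_1,\dots,s_c)$ of $\mathfrak a_d\mathcal O_{X,\xi}$. After henselization,
$$S=\Bbbk(t_1,\dots,t_{m-c})[s_1,\dots,s_c]_{(s)}\longrightarrow\mathcal O_{X,\xi}$$
becomes a finite extension of normal local domains, of some degree $e$.

Let $E_0$ be the exceptional divisor of the blow-up of the closed point of $\operatorname{Spec}S$. The normalized blow-up of $(s)$ in $\mathcal O_{X,\xi}$ is the localization of $Y$, and henselization does not change its closed fibre. So $E$ is the only divisor lying over $E_0$.

We use the standard fact that the trace of a differential form is regular along a divisor if the form is regular along all divisors above it. Since $\sigma$ is regular in codimension one and $S$ is regular, $\operatorname{Tr}\sigma$ is a regular form. In particular it has no pole along $E_0$.

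On the other hand, (9) gives
$$\sigma=\lambda\,d\log s_1\wedge d\log t_1+\sigma',$$
where $\lambda\in\mathbb Q^\times$ and $\sigma'$ is regular along $E$. Therefore
$$\operatorname{Tr}\sigma=e\lambda\,d\log s_1\wedge d\log t_1+\operatorname{Tr}\sigma'.$$
The first term has a pole along $E_0$ and the second does not. This contradiction shows that $\mathcal C=0$, and completes the proof of Theorem B. ∎
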